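\documentclass[10pt]{amsart}

\usepackage{a4wide}
\usepackage{times}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mrH}{\mathrm{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}

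\title{On the failure of the integral Hodge conjecture for Weil classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the integral Hodge conjecture is false for Weil classes. For every imaginary quadratic field there are counterexamples in each even dimension $\geq 8$. The failure is unbounded. On a very general abelian $2n$-fold of Weil type, of any discriminant, each algebraic Weil class is divisible by all inert primes $p\leq n/2-1$ that divide neither the degree of the polarization nor the conductor. Hence the denominators in any solution of the Hodge conjecture for Weil classes grow at least exponentially with the dimension. We also treat Weil classes of arbitrary CM fields, and Chern characters of coherent sheaves.
\end{abstract}
\maketitle

\section{Introduction}
Let $A$ be a complex abelian variety. A class in $\mrH^{2i}(A,\Z)$ is called \emph{algebraic} if it comes from $\CH^i(A)$. According to the Hodge conjecture, every integral class of type $(i,i)$ should have a non-zero algebraic multiple. This is clear for polynomials in divisor classes, and the basic examples of Hodge classes not of that form are due to Weil \cite{Weil}.

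Suppose that $\dim A=2n$ and that an imaginary quadratic field $K$ acts on $A$ up to isogeny, with both embeddings of $K$ occurring $n$ times in the tangent space. Then $A$ is said to be of \emph{Weil type}, and the plane
\[
W_\Q=\textstyle\bigwedge^{2n}_K\mrH^1(A,\Q)\subseteq\mrH^{2n}(A,\Q)
\]
consists of Hodge classes, the \emph{Weil classes}. Polarized abelian varieties of Weil type move in families of dimension $n^2$. For $n\geq2$, no non-zero Weil class on a very general member is a polynomial in divisors. We put $W_\Z=W_\Q\cap\mrH^{2n}(A,\Z)$.

\begin{conj}[Hodge Conjecture for Weil classes]\label{HC}
Every element of $W_\Z$ has a positive multiple that is algebraic.
\end{conj}

This is one of the main test cases for the Hodge conjecture; see \cite{vG} for a survey. The analogous classes for CM fields are at the centre of Deligne's theorem on absolute Hodge cycles \cite{Deligne}. Conjecture \ref{HC} was proved for certain families of fourfolds and sixfolds by Schoen \cite{Schoen} and Koike \cite{Koike}, using Prym varieties. Markman \cite{Markman} proved it for all fourfolds and for the sixfolds of discriminant $-1$, using Chern characters of sheaves. A proof for the members of CM type has been announced in \cite{CM}. All these results are stated with rational coefficients, which leaves the following question.

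\begin{question}[Integral Hodge Conjecture for Weil classes]\label{IHC}
Is every element of $W_\Z$ algebraic? If not, is there an integer $m>0$, depending only on $K$, such that $mW_\Z$ always consists of algebraic classes?
\end{question}

The integral Hodge conjecture for general varieties was disproved by Atiyah and Hirzebruch \cite{AH}. For abelian varieties it stood until the work of Engel, de Gaay Fortman and Schreieder \cite{EGFS}. They showed that on a very general principally polarized abelian variety $(B,\theta)$ of dimension $g\geq4$, no odd multiple of $\theta^c/c!$ is algebraic for $2\leq c\leq g-1$. In \cite{EGFS2} they showed that for $g=6$ the least algebraic multiple of $\theta^5/5!$ is $6$. These counterexamples lie in the $\Q$-algebra generated by divisors. To our knowledge, no obstruction was known for the Weil classes of a very general abelian variety of Weil type.

We answer both parts of Question \ref{IHC} in the negative. By the \emph{conductor} of $A$ we mean the index of $K\cap\mathrm{End}(A)$ in $\Oc_K$. For a prime $p$ we set
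\[
g_2=4,\qquad g_p=2p+1\quad\text{if $p$ is odd}.
\]

\begin{theorem}[cf. Theorem \ref{main}]\label{intro main}
Let $A$ be a very general member of any family of polarized abelian $2n$-folds of Weil type for $K$. Let $p$ be a prime that is inert in $K$ and divides neither the conductor nor the degree of the polarization. If $n>g_p$, then every algebraic class in $W_\Z$ is divisible by $p$.
\end{theorem}

Here a family always means a full family of dimension $n^2$, and its discriminant is arbitrary. For fixed $K$, the product of the inert primes with $g_p<n$ is $e^{(1/4+o(1))n}$. So the multiples predicted by Conjecture \ref{HC} grow at least exponentially (Corollary \ref{growth}).

For the families that contain the products $B\otimes_\Z\Oc$, we can allow any CM field, any order $\Oc$, and ramified primes.

\begin{theorem}[cf. Theorem \ref{CM fields}]\label{intro CM}
Let $\Oc$ be an order in a CM field $K$. Let $A$ be very general in the standard family of Weil type containing the varieties $B\otimes_\Z\Oc$, with $B$ principally polarized of dimension $n$. Suppose that $n\geq g_p$ and that $\Oc/p\Oc$ is not a product of copies of $\F_p$. Then $A$ carries an integral Weil class $w$ such that $mw$ is not algebraic for any $m$ prime to $p$.
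\end{theorem}

Taking $\Oc=\Z[\sqrt{-d}]$ and $p=2$ gives counterexamples for every imaginary quadratic field in every even dimension $\geq8$. Our method also bounds from below the Weil component of the Chern character of any coherent sheaf for which this component is non-zero (Corollary \ref{sheaves}).

The proofs are by specialization. We move $A$ to a member of its family that receives a homomorphism from $B\times B$, with $B$ very general. There a Weil class yields a self-correspondence of $B$ that acts on $\mrH^j(B,\Z)$ as multiplication by $u_j=\Tr_{K/\Q}(c\tau^j)$, for some $c,\tau\in K$. The obstruction is that algebraic correspondences obey Fermat's little theorem, just as the graph of multiplication by an integer $t$ does, for which $u_j=t^j$.

\begin{theorem}[cf. Corollary \ref{congruence}]
Let $B$ be a very general principally polarized abelian variety of dimension $g\geq g_p$. If a cycle in $\CH^g(B\times B)$ acts on each $\mrH^j(B,\Z)$ by an integer $u_j$, then $u_p\equiv u_1\pmod p$.
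\end{theorem}

To prove this, we apply the correspondence to the Poincar\'e bundle and take a Chern class. If the congruence fails, the resulting one-cycle shows that $B$ is a direct factor of a product of Jacobians, up to an isogeny of degree prime to $p$. The link between one-cycles and factors of Jacobians is due to Beckmann and de Gaay Fortman \cite{BdGF} and to Voisin \cite{Voisin}, who also studied the algebraicity of integral K\"unneth components. That $B$ is not such a factor is deduced from the degeneration criterion of \cite{EGFS}, which we evaluate at every prime.

\subsection*{Structure of the paper}
Section \ref{preliminaries} describes the families we work with and collects what we need on curve classes. The congruence is proved in Section \ref{correspondences}. In Section \ref{main section} we construct the specializations and prove the theorems above. Section \ref{closing} contains a result on arbitrary members of the families and lists the cases that are not covered.

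\section{Preliminaries}\label{preliminaries}
We work over $\C$. The cohomology ring of an abelian variety $A$ is identified with the ring of alternating forms on $\mrH_1(A,\Z)$. A subscript $(p)$ denotes the tensor product with the local ring $\Z_{(p)}$.

\subsection{Weil Classes}
We follow \cite[\S4]{Deligne} and \cite[\S\S4--5]{vG}. Let $K$ be a CM field and write $\Tr=\Tr_{K/\Q}$.

\begin{definition}
A \emph{Weil datum} of rank $2n$ consists of
\begin{itemize}
\item a $K$-vector space $V$ of dimension $2n$;
\item a skew-hermitian form $\psi$ on $V$, linear in the first variable, of signature $(n,n)$ at each infinite place;
\item a lattice $\Lambda\subseteq V$ on which $E=\Tr\circ\psi$ takes integer values.
\end{itemize}
Its \emph{degree} is $|\det(E|_\Lambda)|$. Its \emph{conductor} is the index of $\{\alpha\in K\mid\alpha\Lambda\subseteq\Lambda\}$ in $\Oc_K$.
\end{definition}

Let $\Dc$ be the set of $K$-linear complex structures $J$ on $V_\R$ for which $E(x,Jy)$ is symmetric and positive definite. It is a bounded symmetric domain, and in particular connected. For $J\in\Dc$, the torus $A_J=(V_\R/\Lambda,J)$ is an abelian variety polarized by $E$. We call $(A_J)_{J\in\Dc}$ the \emph{family} of the datum. Every polarized abelian variety of Weil type belongs to such a family. The Weil classes are
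\[
W_\Q=\{\Tr\circ\,\omega\mid\omega\colon\textstyle\bigwedge_K^{2n}V\to K\text{ is $K$-linear}\}\subseteq\mrH^{2n}(A_J,\Q),
\]
and $W_\Z$ consists of those that are integer valued on $\Lambda$. These groups do not depend on $J$.

\begin{definition}\label{standard}
Let $L=\Z^{2n}$, with its standard symplectic form $\langle\,,\rangle$, and let $\Oc$ be an order in $K$. The \emph{standard datum} is given by
\[
V=L\otimes K,\qquad\psi(x\otimes\alpha,y\otimes\beta)=\langle x,y\rangle\alpha\bar\beta,\qquad\Lambda=L\otimes\Oc.
\]
\end{definition}

\begin{remark}\label{tensor}
Let $B=(L_\R/L,J_B)$ be principally polarized by $\langle\,,\rangle$. Then
\[
E(x\otimes\alpha,J_By\otimes\beta)=\langle x,J_By\rangle\Tr(\alpha\bar\beta)
\]
is a tensor product of two positive definite symmetric forms. So $J_B\otimes1\in\Dc$, and the corresponding member of the standard family is $B\otimes_\Z\Oc$.
\end{remark}

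The next lemma says that, locally at a good inert prime, any datum is standard up to a summand of rank two.

\begin{lemma}\label{basis}
Let $K$ be imaginary quadratic. Let $p$ be inert in $K$ and prime to the degree and the conductor of a Weil datum of rank $2n$. Put $R=\Oc_{K,(p)}$. Then $\Lambda_{(p)}$ has an $R$-basis
\[
e_1,f_1,\dots,e_{n-1},f_{n-1},v_+,v_-
\]
with the following properties:
\begin{enumerate}[(i)]
\item $\psi(e_i,e_j)=\psi(f_i,f_j)=0$ and $\psi(e_i,f_j)=\delta_{ij}$;
\item $v_+$ and $v_-$ are orthogonal to each other and to all $e_i,f_i$;
\item for a fixed embedding $K\subseteq\C$, we have $\mathrm{Im}\,\psi(v_+,v_+)>0>\mathrm{Im}\,\psi(v_-,v_-)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Oc_K=\Z[\tau]$ and $\delta=\tau-\bar\tau$. The ring $R$ is a discrete valuation ring with uniformizer $p$, and $\delta$ is a unit in it. As $p$ is prime to the conductor, $\Lambda_{(p)}$ is an $R$-module, hence free. The form $E$ is unimodular on $\Lambda_{(p)}$ and $R$ is self-dual for the trace. So $\psi$ is $R$-valued and unimodular on $\Lambda_{(p)}$.

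Suppose $n\geq2$. The rational quadratic form $\delta\psi(x,x)$ is indefinite and has $4n\geq5$ variables. By Meyer's theorem it has a non-trivial zero $e$, which we scale to be primitive in $\Lambda_{(p)}$. Choose $f'\in\Lambda_{(p)}$ with $\psi(e,f')=1$, and write $\psi(f',f')=t\delta$ with $t\in\Z_{(p)}$. Since
\[
\psi(f'+ae,f'+ae)=t\delta+a-\bar a,
\]
the vector $f=f'-t\tau e$ is isotropic, and $\psi(e,f)=1$. Thus $Re\oplus Rf$ is an orthogonal summand. Its complement is unimodular of signature $(n-1,n-1)$.

By induction we are reduced to $n=1$. Modulo $p$, the form $\delta\psi$ is a non-degenerate hermitian form over $\F_{p^2}$, so it has a non-isotropic vector. A lift of this vector spans an orthogonal summand. We obtain an orthogonal basis, and (iii) holds after reordering because the signature is $(1,1)$.
\end{proof}

\subsection{Specialization}
It is convenient to work with a condition that is weaker than algebraicity.

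\begin{definition}
A class $\gamma\in\mrH^{2k}(A,\Z)$ on an abelian variety $A$ is \emph{weakly algebraic} if there is a $\xi\in K_0(A)$ with
\[
\ch(\xi)=\gamma+(\text{terms of cohomological degree}>2k).
\]
\end{definition}

Weakly algebraic classes of a given degree form a group. It contains the algebraic classes, since $\ch(\Oc_Z)=[Z]+\cdots$ for a subvariety $Z$. The notion is preserved by pullback. Abelian varieties have trivial Todd class, so by Grothendieck--Riemann--Roch it is also preserved by pushforward along homomorphisms.

\begin{lemma}\label{specialization}
Fix a Weil datum and let $J\in\Dc$ be very general. A class that is weakly algebraic on $A_J$ is weakly algebraic on $A_{J'}$ for every $J'\in\Dc$.
\end{lemma}
\begin{proof}
The family is projective over $\Dc$. Each element of $K_0$ of a fibre is a difference of two coherent sheaves. Every such pair of sheaves occurs in one of countably many fibre products of relative Quot spaces, and these are proper over $\Dc$. On a connected component of such a space the two Chern characters are constant, and the image of the component is a closed analytic subset of $\Dc$. It suffices that $J$ lie outside those of these countably many images that differ from $\Dc$.
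\end{proof}

\subsection{Curve Classes}
\subsubsection{Factors of Jacobians}
We use the following result of Beckmann and de Gaay Fortman.

\begin{theorem}[{\cite[Theorem 1.2]{BdGF}}]\label{Jacobians}
Let $P$ be a product of Jacobians of smooth projective curves. Then every Hodge class in $\mrH_2(P,\Z)$ is algebraic.
\end{theorem}

\begin{definition}
An abelian variety $B$ is a \emph{Jacobian factor at $p$} if there are a product of Jacobians $P$ and homomorphisms $s\colon B\to P$ and $f\colon P\to B$ such that $f\circ s$ is multiplication by an integer $m$ prime to $p$.
\end{definition}

In this case, for every Hodge class $\kappa\in\mrH_2(B,\Z)$, the class $m^2\kappa=f_\ast(s_\ast\kappa)$ is algebraic by Theorem \ref{Jacobians}.

Let $g=\dim B$. Write $\mathcal P$ for the Poincar\'e bundle on $B\times\hat B$ and put $\ell=c_1(\mathcal P)\in\mrH^1(B,\Z)\otimes\mrH^1(\hat B,\Z)$. The following lemma is a $p$-local form of an argument from \cite{BdGF} and \cite{Voisin}.

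\begin{lemma}\label{factor}
Suppose that there is a one-cycle on $B\times\hat B$ whose K\"unneth component in $\mrH^{2g-1}(B)\otimes\mrH^{2g-1}(\hat B)$ equals $a\,\ell^{2g-1}/(2g-1)!$, with $a$ an integer prime to $p$. Then $B$ is a Jacobian factor at $p$.
\end{lemma}
\begin{proof}
By Poincar\'e duality, this component is a map $\mrH_1(B,\Z)=\mrH^1(\hat B,\Z)\to\mrH_1(B,\Z)$. Write $\ell=\sum_kx_k\otimes\hat x_k$ in dual bases. Then
\[
\frac{\ell^{2g-1}}{(2g-1)!}=\sum_k\pm\prod_{i\neq k}x_i\otimes\prod_{i\neq k}\hat x_i,
\]
so the map is $a$ times an isomorphism.

Write the cycle as $\sum_in_i(f_i,h_i)_\ast[C_i]$, with $C_i$ smooth projective curves. Up to sign, the same map is $\sum_in_if_{i\ast}\circ s_i$, where $s_i$ is the composition
\[
\mrH_1(B,\Z)=\mrH^1(\hat B,\Z)\overset{h_i^\ast}{\to}\mrH^1(C_i,\Z)\cong\mrH_1(C_i,\Z).
\]
The $s_i$ are morphisms of Hodge structures, so they define a homomorphism $s\colon B\to P=\prod_i\mathrm{Jac}(C_i)$. The maps $n_if_{i\ast}$ define $f\colon P\to B$, and $f\circ s$ is an isogeny of degree $a^{2g}$. After precomposing $s$ with a suitable isogeny of $B$, it becomes multiplication by $a^{2g}$.
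\end{proof}

\subsubsection{The Degeneration Criterion}
Consider a connected oriented graph without loops, with $g+1$ vertices and edge set $S$. Let $\partial(v,s)\in\{0,\pm1\}$ be its incidence matrix and let $U\subseteq\Z^S$ be the span of the rows. Put $G=\Z^S/(U+p\Z^S)$. For $s\in S$, let $x_s$ be the element of the group ring $\F_p[G]$ given by the $s$-th basis vector.

\begin{theorem}[Engel--de Gaay Fortman--Schreieder \cite{EGFS}]\label{EGFS}
Let $(B,\theta)$ be a very general principally polarized abelian variety of dimension $g$. Let $C\subseteq B$ be a curve of class $m\,\theta^{g-1}/(g-1)!$.
\begin{enumerate}[(i)]
\item If $g\geq4$, then $m$ is even.
\item If $p\nmid m$, then for every graph as above there are elements $b_s\in\F_p[G]$, for $s\in S$, each with non-zero augmentation, such that
\begin{equation}\label{solution}
\sum_{s\in S}\partial(v,s)(x_s-1)b_s=0\qquad\text{for every vertex }v.
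\end{equation}
\end{enumerate}
\end{theorem}

Part (i) is contained in \cite[Theorem 1.1]{EGFS}. Part (ii) is the general criterion of that paper, which is also the basis of \cite{EGFS2}. We apply it to a matroidal family of the graphic matroid, to whose fibres $B$ specializes. In the language used there, the conclusion is that this matroid has a $p$-indivisible $\Z/p$-solution in its $p$-Albanese graph. That graph is the Cayley graph of $G$ for the generators $x_s$. A one-chain of colour $s$ in it is an element $b_s\in\F_p[G]$, with boundary $(x_s-1)b_s$, which gives the formulation above.

\begin{prop}\label{bipartite}
For the complete bipartite graph $K_{3,r}$ with $r\geq2p-1$, there are no elements $b_s$ as in Theorem \ref{EGFS}(ii).
\end{prop}
\begin{proof}
Index the edges by pairs $(i,j)$ with $1\leq i\leq3$ and $1\leq j\leq r$, and orient them all from the first part to the second. The abelian group $G$ is generated by the $x_{ij}$, subject to
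\[
x_{ij}^p=1,\qquad\prod_jx_{ij}=1,\qquad\prod_ix_{ij}=1.
\]
Suppose that the $b_{ij}$ exist. They are units, because $\F_p[G]$ is local. The equations \eqref{solution} read
\[
(\mathrm A_i)\quad\sum_j(x_{ij}-1)b_{ij}=0,\qquad\qquad(\mathrm B_j)\quad\sum_i(x_{ij}-1)b_{ij}=0.
\]
Let $T=\F_p[z_1,\dots,z_r]/(z_1^2,\dots,z_r^2)$, and let $\sigma_k\in T$ be the $k$-th elementary symmetric polynomial. Put $Q=T/(\sigma_1+\dots+\sigma_r)$, so that $\prod_j(1+z_j)=1$ in $Q$. We have $(1+z_j)^p=1$ and $(1+z_j)^{-1}=1-z_j$. Hence there is a ring homomorphism
\[
\varphi\colon\F_p[G]\to Q,\qquad x_{1j}\mapsto1+z_j,\quad x_{2j}\mapsto1-z_j,\quad x_{3j}\mapsto1.
\]
For $j\neq k$ we lift it to $\varphi_{jk}\colon\F_p[G]\to Q[\epsilon]/(\epsilon^2)$ by changing four of the values:
\[
x_{1j}\mapsto(1+z_j)(1-\epsilon),\quad x_{3j}\mapsto1+\epsilon,\quad x_{1k}\mapsto(1+z_k)(1+\epsilon),\quad x_{3k}\mapsto1-\epsilon.
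\]

Applying $\varphi_{jk}$ to $(\mathrm A_3)$ gives $\varphi(b_{3j})=\varphi(b_{3k})$. Call this common value $b$; it is a unit of $Q$. Applying $\varphi_{jk}$ to $(\mathrm B_j)$ and reducing modulo $z_j$ gives $\varphi(b_{1j})\equiv b\pmod{z_j}$. Since $z_j^2=0$, applying $\varphi$ to $(\mathrm A_1)$ now gives $b\sigma_1=0$. So $\sigma_1=0$ in $Q$, that is,
\[
\sigma_1=h\cdot(\sigma_1+\dots+\sigma_r)\qquad\text{for some }h\in T.
\]
Comparing linear terms shows that $h$ has constant term $1$, so $h$ is a unit. Thus $\sigma_1+\dots+\sigma_r$ lies in the homogeneous ideal $\sigma_1T$, and therefore so does $\sigma_p$.

In $T$ we have $\sigma_k\sigma_l=\binom{k+l}{k}\sigma_{k+l}$. In particular $\sigma_{p-1}\sigma_1=0$, and it follows that $\sigma_{p-1}\sigma_p=0$. But
\[
\sigma_{p-1}\sigma_p=\binom{2p-1}{p}\sigma_{2p-1}=\sigma_{2p-1},
\]
which is non-zero because $r\geq2p-1$. This is a contradiction.
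\end{proof}

\begin{cor}\label{not factor}
A very general principally polarized abelian variety of dimension $g\geq g_p$ is not a Jacobian factor at $p$.
\end{cor}
\begin{proof}
On such a variety, the class of every curve is an integer multiple of $\theta^{g-1}/(g-1)!$. This integer is divisible by $p$. For $p=2$ this is Theorem \ref{EGFS}(i). For odd $p$ it follows from Theorem \ref{EGFS}(ii) and Proposition \ref{bipartite} with $r=g-2$. So no multiple of $\theta^{g-1}/(g-1)!$ by an integer prime to $p$ is algebraic, whereas on a Jacobian factor at $p$ one of them would be.
\end{proof}

\section{A Congruence for Self-Correspondences}\label{correspondences}
In this section $B=L_\R/L$ is an abelian variety of dimension $g$.

\subsection{Scalar Correspondences}
Let $\det\in\mrH^{2g}(B,\Z)$ be the class of a point, viewed as an alternating form on $L$. For $t\in\Z$, the class of the graph of multiplication by $t$ is the pullback of $\det$ along $(x,y)\mapsto y-tx$. As an alternating form in vectors $(x_k,y_k)\in L\oplus L$, it is
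\begin{equation}\label{graph}
\det(y_1-tx_1,\dots,y_{2g}-tx_{2g})=\sum_{j=0}^{2g}t^j\pi_j,\qquad\pi_j\in\mrH^j(B,\Z)\otimes\mrH^{2g-j}(B,\Z).
\end{equation}
We let a class $\gamma$ on $B\times B$ act by $\beta\mapsto\pr_{1\ast}(\gamma\cdot\pr_2^\ast\beta)$. The graph acts on $\mrH^j(B)$ as $t^j$, so $\pi_j$ acts as the projection to $\mrH^j(B)$. The same holds after taking the product with a further variety. In particular, $\sum_ju_j\pi_j$ is an integral class if and only if all $u_j$ are integers.

Equation \eqref{graph} is a polynomial identity in $t$. Let $K$ be a number field and extend $\det$ to $L\otimes K$ by $K$-multilinearity. For $c,\tau\in K$ we then have
\begin{equation}\label{trace}
\Tr\bigl(c\cdot\det(y_1-\tau x_1,\dots,y_{2g}-\tau x_{2g})\bigr)=\sum_{j=0}^{2g}\Tr(c\tau^j)\,\pi_j.
\end{equation}

\subsection{From Correspondences to Curves}
The next proof uses the denominators of an exponential series, in the manner of the Dieudonn\'e--Dwork lemma.

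\begin{prop}\label{criterion}
Let $p\leq2g$ be a prime. Suppose that $\gamma=\sum_ju_j\pi_j$ is weakly algebraic, with $u_j\in\Z$ and $u_p\not\equiv u_1\pmod p$. Then $B$ is a Jacobian factor at $p$.
\end{prop}
\begin{proof}
After multiplying $\gamma$ by an integer, we may assume that $u_1-u_p\equiv1\pmod p$. Adding the graph of multiplication by $t$ replaces $u_j$ by $u_j+t^j$, which preserves this congruence. The matrix $(t^j)_{1\leq t,j\leq p-1}$ is invertible modulo $p$, so in this way we can prescribe $u_1,\dots,u_{p-1}$ modulo $p$. We may therefore assume that
\begin{equation}\label{normal form}
u_1\equiv1,\qquad u_2\equiv\dots\equiv u_p\equiv0\pmod p.
\end{equation}

Choose $\xi\in K_0(B\times B)$ such that $\ch(\xi)-\gamma$ has only terms of degree $>2g$. Using the projections of $B\times B\times\hat B$, define
\[
\eta=\pr_{13!}(\pr_{12}^\ast\xi\otimes\pr_{23}^\ast\mathcal P)\in K_0(B\times\hat B).
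\]
Inside the even rational cohomology of $B\times\hat B$, consider the subring and the ideal
\[
M=\bigoplus_{a\geq b}\mrH^a(B)\otimes\mrH^b(\hat B),\qquad I=\bigoplus_{a>b}\mrH^a(B)\otimes\mrH^b(\hat B)\subseteq M,
\]
where the sums run over $a\equiv b\pmod2$. By Grothendieck--Riemann--Roch, $\ch(\eta)$ is obtained by letting $\ch(\xi)$ act on the first factor of $\ch(\mathcal P)=\sum_j\ell^j/j!$. We have $\ell^j\in\mrH^j(B)\otimes\mrH^j(\hat B)$, and the terms of $\ch(\xi)-\gamma$ raise the degree on $B$. Hence $\ch(\eta)\in M$ and
\[
\ch(\eta)\equiv\sum_ju_j\frac{\ell^j}{j!}\pmod I.
\]

The total Chern class is $c(\eta)=\exp\bigl(\sum_{j\geq1}(-1)^{j-1}(j-1)!\,\ch_j(\eta)\bigr)$. Define numbers $a_N$ by
\[
\exp\Bigl(\sum_{j=1}^{2g}(-1)^{j-1}u_j\frac{X^j}{j}\Bigr)=\sum_{N\geq0}a_N\frac{X^N}{N!}.
\]
Then $c_N(\eta)\equiv a_N\ell^N/N!\pmod I$. So the K\"unneth component of $c_N(\eta)$ in $\mrH^N(B)\otimes\mrH^N(\hat B)$ is $a_N\ell^N/N!$.

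We have $a_0=1$, and differentiating the series gives, for $1\leq N\leq2g$,
\[
a_N=\sum_{j=1}^N(-1)^{j-1}\frac{(N-1)!}{(N-j)!}\,u_j\,a_{N-j}.
\]
Thus these $a_N$ are integers. The terms with $2\leq j\leq p$ vanish modulo $p$ by \eqref{normal form}. So do the terms with $j>p$, because $(N-1)!/(N-j)!$ is then a product of at least $p$ consecutive integers. It follows that $a_N\equiv a_{N-1}\equiv\dots\equiv1\pmod p$.

Chern classes of elements of $K_0$ are defined in the integral Chow ring, so $c_{2g-1}(\eta)$ is the class of a one-cycle on $B\times\hat B$. We conclude by Lemma \ref{factor}.
\end{proof}

Together with Corollary \ref{not factor}, this gives the obstruction that we will use.

\begin{cor}\label{congruence}
Let $B$ be a very general principally polarized abelian variety of dimension $g\geq g_p$. If $\sum_ju_j\pi_j\in\mrH^{2g}(B\times B,\Z)$ is weakly algebraic, then $u_p\equiv u_1\pmod p$.\qed
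\end{cor}

\section{Application to the Integral Hodge Conjecture}\label{main section}
We first treat imaginary quadratic fields and arbitrary discriminants, then general CM fields, and finally Chern characters.

\subsection{Imaginary Quadratic Fields}

\begin{theorem}\label{main}
Let $K$ be imaginary quadratic, and let $A$ be a very general member of the family of a Weil datum of rank $2n$. Let $p$ be inert in $K$ and prime to the degree and the conductor. If $n>g_p$, then every weakly algebraic class in $W_\Z$ lies in $pW_\Z$.
\end{theorem}
\begin{proof}
Suppose that $w=\Tr\circ\,\omega\in W_\Z$ is weakly algebraic on $A$ and not divisible by $p$. By Lemma \ref{specialization}, it is weakly algebraic on every member of the family. Put $g=n-1$, write $\Oc_K=\Z[\tau]$ and $R=\Oc_{K,(p)}$, and identify $K\otimes\R$ with $\C$. Choose a basis as in Lemma \ref{basis} and let
\[
\omega_0=\omega(e_1,f_1,\dots,e_g,f_g,v_+,v_-).
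\]
The set of values of $w$ on $\Lambda_{(p)}$ is $\Tr(R\omega_0)$. As $w$ is integral and not divisible by $p$, this set equals $\Z_{(p)}$. After replacing $v_+$ by $\rho v_+$ for a suitable non-zero $\rho\in R$, we have
\begin{equation}\label{unit}
\Tr(\omega_0)=1,\qquad\Tr(R\omega_0)\subseteq\Z_{(p)}.
\end{equation}
Properties (i)--(iii) of Lemma \ref{basis} are not affected.

We now choose the special member. Let $L$ be the $\Z$-span of the $e_i$ and $f_i$. The restriction of $\psi$ to $L$ is the standard symplectic form, and there is an orthogonal decomposition
\[
V_\R=(L\otimes K)_\R\oplus\C v_+\oplus\C v_-.
\]
Let $B=(L_\R/L,J_B)$ be a very general principally polarized abelian variety of dimension $g$. Let $J$ act on the three summands by $J_B\otimes1$, by $i$ and by $-i$, respectively. For $\alpha\in\C$ we have
\[
E(\alpha v_\pm,J\alpha v_\pm)=\pm2|\alpha|^2\,\mathrm{Im}\,\psi(v_\pm,v_\pm).
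\]
So $J\in\Dc$, by Lemma \ref{basis}(iii) and Remark \ref{tensor}.

Let $C$ be the elliptic curve $\C/\Oc_K$. Choose an integer $N$ prime to $p$ such that $\Lambda$ contains $N$ times the $\Oc_K$-span of the vectors $e_i,f_i,v_\pm$. The map
\[
(x,y,\alpha)\mapsto N(y-\tau x+\alpha v_++\bar\alpha v_-)
\]
is complex linear for $J$ and sends $L\oplus L\oplus\Oc_K$ into $\Lambda$. It therefore defines a homomorphism $\Phi\colon B\times B\times C\to A_J$. The class
\[
\gamma=\pr_{12\ast}\Phi^\ast w\in\mrH^{2g}(B\times B,\Z)
\]
is weakly algebraic.

Up to sign, integration over $C$ amounts to inserting the basis $1,\tau$ of $\mrH_1(C,\Z)$. So the value of $\gamma$ on vectors $(x_k,y_k)\in L\oplus L$ is
\begin{align*}
&\pm N^{2n}\Tr\bigl(\omega(y_1-\tau x_1,\dots,y_{2g}-\tau x_{2g},\,v_++v_-,\,\tau v_++\bar\tau v_-)\bigr)\\
&\qquad=\pm N^{2n}\Tr\bigl((\bar\tau-\tau)\,\omega_0\det(y_1-\tau x_1,\dots,y_{2g}-\tau x_{2g})\bigr).
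\end{align*}
By \eqref{trace} we get $\gamma=\sum_ju_j\pi_j$, where
\[
u_j=\pm N^{2n}\Tr\bigl((\bar\tau-\tau)\,\omega_0\,\tau^j\bigr)
\]
and the sign does not depend on $j$. Since $p$ is inert, $\tau^p\equiv\bar\tau\pmod{pR}$. Using \eqref{unit}, we find
\[
u_p-u_1\equiv\pm N^{2n}(\bar\tau-\tau)^2\Tr(\omega_0)=\pm N^{2n}\,\mathrm{disc}(K)\not\equiv0\pmod p.
\]
As $g\geq g_p$, this contradicts Corollary \ref{congruence}.
\end{proof}

\begin{cor}\label{growth}
Fix an imaginary quadratic field $K$, and let $D_n$ be the product of the inert primes $p$ with $g_p<n$. Consider a Weil datum of rank $2n$ whose degree and conductor have no inert prime factor, such as the standard datum for $\Oc_K$. On a very general member of its family, every algebraic Weil class is divisible by $D_n$. Moreover, $D_n=e^{(1/4+o(1))n}$ as $n\to\infty$.
\end{cor}
\begin{proof}
The standard datum for $\Oc_K$ has conductor $1$, and its degree is a power of $|\mathrm{disc}(K)|$. The divisibility is Theorem \ref{main}. The estimate follows from the prime number theorem in arithmetic progressions, as the inert primes have density $1/2$.
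\end{proof}

\subsection{General CM Fields}

\begin{theorem}\label{CM fields}
Let $\Oc$ be an order in a CM field $K$, and let $A$ be a very general member of the family of the standard datum of rank $2n$. Suppose that $n\geq g_p$ and that $\Oc/p\Oc$ is not a product of copies of $\F_p$. Then there is a class $w\in W_\Z$ such that $mw$ is not weakly algebraic on $A$ for any $m$ prime to $p$.
\end{theorem}
\begin{proof}
A finite commutative $\F_p$-algebra on which Frobenius is the identity is a product of copies of $\F_p$. So there is a $\tau\in\Oc$ with $\tau^p-\tau\notin p\Oc$. Every linear form $\Oc\to\Z$ is of the shape $\Tr(c\,\cdot)$ with $c\in K$. Hence we can choose $c$ such that
\[
\Tr(c\Oc)\subseteq\Z,\qquad\Tr(c\tau^p)\not\equiv\Tr(c\tau)\pmod p.
\]
Let $B=L_\R/L$ be a very general principally polarized abelian variety of dimension $n$, and put $w=\Tr(c\cdot\det)\in W_\Z$.

Suppose that $mw$ is weakly algebraic on $A$. By Lemma \ref{specialization} and Remark \ref{tensor}, it is weakly algebraic on $B\otimes_\Z\Oc$. Consider the homomorphism
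\[
B\times B\to B\otimes_\Z\Oc,\qquad(x,y)\mapsto y\otimes1-x\otimes\tau.
\]
By \eqref{trace}, the pullback of $mw$ is $\sum_jm\Tr(c\tau^j)\pi_j$. Corollary \ref{congruence} shows that $p$ divides $m$.
\end{proof}

\begin{cor}
For all $d\geq1$ and $n\geq4$, there is a family of polarized abelian $2n$-folds of Weil type for $\Q(\sqrt{-d})$ whose very general member has an integral Weil class with no algebraic odd multiple.
\end{cor}
\begin{proof}
Take $\Oc=\Z[\sqrt{-d}]$ and $p=2$. The ring $\Oc/2\Oc=\F_2[X]/((X+d)^2)$ is not reduced.
\end{proof}

\subsection{Chern Characters}
Let $K$ be imaginary quadratic and let $A$ be very general of Weil type, of dimension $2n\geq4$, with polarization class $\lambda$. The ring of rational Hodge classes of $A$ is $\Q[\lambda]\oplus W_\Q$; see \cite{Weil} and \cite[Theorem 6.12]{vG}. So the Chern character of any $\xi\in K_0(A)$ has a well-defined component $w(\xi)\in W_\Q$. Passing from Chern characters to Chern classes would cost a factor $(n-1)!$ and destroy the divisibility. We avoid this because Theorem \ref{main} applies to weakly algebraic classes.

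\begin{cor}\label{sheaves}
In the situation of Theorem \ref{main}, assume that $p+1$ does not divide $2n$. Then $w(\xi)\in p\,W_{\Z,(p)}$ for every $\xi\in K_0(A)$.
\end{cor}
\begin{proof}
Write $w(\xi)=\Tr\circ\,\omega$. Choose $\alpha\in K\cap\mathrm{End}(A)$ that reduces to a generator of $\F_{p^2}^\times$. Then $\bar\alpha/\alpha\equiv\alpha^{p-1}$ has order $p+1$ modulo $p$. Hence $\beta=\alpha^{2n}-\bar\alpha^{2n}$ is a unit of $R=\Oc_{K,(p)}$. Both $\alpha^\ast$ and $\bar\alpha^\ast$ multiply $\lambda$ by $\alpha\bar\alpha$, so
\[
\ch(\alpha^\ast\xi-\bar\alpha^\ast\xi)=\Tr\circ(\beta\omega).
\]
On a space with torsion-free cohomology, the lowest term of a Chern character is an integral class \cite[\S2.5]{AH2}. So $\Tr\circ(\beta\omega)$ is a weakly algebraic element of $W_\Z$, and it is divisible by $p$ by Theorem \ref{main}. As $\Lambda_{(p)}$ is stable under $\beta^{-1}$, the form $\Tr\circ\,\omega$ also takes values in $p\Z_{(p)}$ on $\Lambda_{(p)}$.
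\end{proof}

\section{Closing Remarks}\label{closing}

\subsection{Arbitrary Members of the Family}
Schoen's cycles \cite{Schoen} are constructed on isogeny factors of Jacobians. At an inert prime, a presentation as a Jacobian factor is in fact necessary for the Weil classes to be algebraic. This needs no generality assumption on $A$.

\begin{prop}
Let $A$ be an abelian $2n$-fold of Weil type for an imaginary quadratic field $K$. Let $p$ be inert in $K$ and prime to the conductor. If $mW_\Z$ consists of algebraic classes for some $m$ prime to $p$, then $A$ is a Jacobian factor at $p$.
\end{prop}
\begin{proof}
If $p>4n$, apply Lemma \ref{factor} to $\ell^{4n-1}$. Assume now that $p\leq4n$. Choose $\tau\in K\cap\mathrm{End}(A)$ such that $R=\Oc_{K,(p)}$ equals $\Z_{(p)}[\tau]$.

Let $z_1,\dots,z_{2n}$ be the coordinates for an $R$-basis of $\Lambda_{(p)}$, and put $\omega=z_1\wedge\dots\wedge z_{2n}\in\mrH^{2n}(A,R)$. Then $\omega=w_1+\tau w_2$ with $w_1,w_2\in W_{\Z,(p)}$. Since $p$ is unramified, the $z_k$ and $\bar z_k$ form an $R$-basis of $\Hom_\Z(\Lambda,R)$. So $\omega\wedge\bar\omega$ is a unit $\nu\in R^\times$ times the class of a point.

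Define $q_1,q_2\colon A\times A\to A$ by $q_1(x,y)=y-\tau x$ and $q_2(x,y)=y-\bar\tau x$. The form $\omega$ is linear and $\bar\omega$ is antilinear over $K$ in each variable. Thus, in both $q_1^\ast\omega$ and $q_2^\ast\bar\omega$, each occurrence of $-x$ contributes a factor $\tau$. Comparing with \eqref{graph} gives
\[
q_1^\ast\omega\wedge q_2^\ast\bar\omega=\nu\sum_j\tau^j\pi_j.
\]
Choose $c\in R$ with $\Tr(c(\bar\tau-\tau))=1$, and apply $\Tr(c\nu^{-1}\,\cdot)$ to the coefficients. We see that $\sum_j\Tr(c\tau^j)\pi_j$ is a $\Z_{(p)}$-linear combination of the classes $q_1^\ast w_i\wedge q_2^\ast w_k$. So its product with some integer prime to $p$ is algebraic. As $\Tr(c\tau^p)-\Tr(c\tau)\equiv1\pmod p$, Proposition \ref{criterion} applies.
\end{proof}

\subsection{Remaining Cases}
If $p$ is prime to the conductor and splits completely in $K$, then $\tau^p\equiv\tau$ modulo $p$ for all $\tau\in\Oc_K$, and our argument gives no condition at $p$. It also does not decide Question \ref{IHC} for fourfolds and sixfolds. Finally, in each dimension only finitely many primes are obstructed, so our results do not contradict Conjecture \ref{HC}.

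\end{document}
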